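\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\bL}{\mathbf L}
\newcommand{\bu}{\mathbf u}

\begin{document}
\title[A power saving at every centre]{The hyperbolic lattice point problem in conjugacy classes: a power saving at every centre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F72; Secondary 30F60, 37D40}

\begin{abstract}
We lower the exponent $2/3$ in Good's error term for the hyperbolic lattice point problem in conjugacy classes, for every class and uniformly in the centre. The result holds for all closed hyperbolic surfaces of any given genus, outside a set of Hausdorff codimension at least $1/8$ in Teichm\"uller space. For almost every surface of genus at least $7$ we also lower Selberg's exponent in the classical problem, uniformly in both points.
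\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Gamma$ is a cocompact Fuchsian group and $\rho$ is the distance on the hyperbolic plane $\mathbb H$. Choose a real orthonormal basis of Laplace eigenfunctions $u_j$ on $\Gamma\backslash\mathbb H$, with eigenvalues $s_j(1-s_j)$. The classical lattice point problem concerns the error term in
\[
\#\{\gamma\in\Gamma:2\cosh\rho(\gamma z,w)\le X\}
=\sum_{1/2<s_j\le1}\sqrt\pi\,\frac{\Gamma(s_j-\frac12)}{\Gamma(s_j+1)}u_j(z)u_j(w)X^{s_j}+E(X;z,w).
\]
By a theorem of Selberg \cite{selberg}, it is $O(X^{2/3})$.

Huber \cite{huber1,huber2} asked what happens when $\gamma$ is confined to a hyperbolic conjugacy class $\cH$. Suppose that $\cH$ has translation length $\mu$ and contains a power of the primitive element $g$, whose axis is $\ell$. The counting function is
\begin{align*}
N(\cH,X;z)&=\#\{\gamma\in\cH:\sinh(\rho(z,\gamma z)/2)\le X\sinh(\mu/2)\}\\
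&=\#\{\gamma\in\langle g\rangle\backslash\Gamma:\cosh\rho(\gamma z,\ell)\le X\}.
\end{align*}
With $\hat u_j$ the integral of $u_j$ over $\langle g\rangle\backslash\ell$, the error term is
\[
E(\cH,X;z)=N(\cH,X;z)-\sum_{1/2<s_j\le1}A(s_j)\hat u_ju_j(z)X^{s_j},\qquad
A(s)=\frac{2\sqrt\pi\,\Gamma(s-\frac12)}{s\,\Gamma(s/2)^2}.
\]
Good \cite{good} showed that
\begin{equation}\label{good}
E(\cH,X;z)=O(X^{2/3})
\end{equation}
at every centre $z$. Chatzakos and Petridis \cite{cp} found a simpler proof. They also bounded the second radial moment and the second and fourth spatial moments, and conjectured that $E(\cH,X;z)=O(X^{1/2+\epsilon})$.

Most later progress involves an average over the centre, or an exceptional set of centres. Local averages in the classical problem were treated by Petridis and Risager \cite{pr} and by Bir\'o \cite{biro}. Chatzakos and Dimakis \cite{cd} proved $E(X;z,w)=O(X^{1/2+\epsilon})$ for fixed $w$ and almost every $z$, and Voskou \cite{voskou} proved the conjecture of \cite{cp} for almost every $z$. For the modular group and certain pairs of Heegner points, Chatzakos, Cherubini, Lester and Risager \cite{cclr} saved a power of $\log X$ in Selberg's bound. To our knowledge, neither exponent $2/3$ has been lowered in the literature at all centres, for any group.

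We allow an exceptional set of groups, and no exceptional centres. Let $\mathcal T$ be the Teichm\"uller space of $\Gamma$ and $m$ its real dimension. If $\Gamma\backslash\mathbb H$ has genus $\mathrm g$ and $\mathrm n$ cone points, then $m=6\mathrm g-6+2\mathrm n$. In section \ref{averaging} we prove our main result.

\begin{theorem}\label{main}
Suppose that $m\ge6$. There is a set $\mathcal X\subset\mathcal T$ of Hausdorff dimension at most $m-1/8$ with the following property. For each group $\Gamma$ in $\mathcal T\setminus\mathcal X$ there is a $\delta>0$ such that, for every hyperbolic conjugacy class $\cH$ of $\Gamma$,
\[
\sup_{z\in\mathbb H}|E(\cH,X;z)|\ll_{\Gamma,\cH}X^{2/3-\delta}.
\]
In particular, this holds for almost every closed hyperbolic surface of each genus $\mathrm g\ge2$.
\end{theorem}

In section \ref{classical} we apply the method to the classical problem.

\begin{theorem}\label{second}
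Suppose that $m\ge36$, as is the case for closed surfaces of genus at least $7$. For each $\Gamma\in\mathcal T$ outside a set of Hausdorff dimension at most $m-1/4$, there is a $\delta>0$ such that
\[
\sup_{z,w\in\mathbb H}|E(X;z,w)|\ll_\Gamma X^{2/3-\delta}.
\]
\end{theorem}

\begin{remark}
Theorem \ref{main} falls short of the conjecture of \cite{cp}. The number $\delta$ is small and depends on the group, and the proof does not decide whether a given group is exceptional. Groups with cusps and groups with $m<6$ are not treated.
\end{remark}

\begin{remark}
For $\Gamma\notin\mathcal X$, the fourth moment bound of \cite{cp} now gives
\[
\int_{\Gamma\backslash\mathbb H}|E(\cH,X;z)|^{2n}\,d\mu(z)\ll X^{2+(2n-4)(2/3-\delta)}\log^4X\qquad(n\ge3).
\]
This saves a power of $X$ over interpolation with \eqref{good}.
\end{remark}

\begin{remark}
Averaging over Teichm\"uller space is mentioned in \cite{cd} as an approach that was tried and may be worth pursuing. Averages over perturbations of the Laplacian are used for related semiclassical questions in \cite{er,iv}. Section \ref{sums} builds on the almost orthogonality arguments of Dolgopyat \cite{dolgopyat} and Tsujii \cite{tsujii} for transfer operators. Section \ref{averaging} uses the Hardy--Littlewood majorant principle for even moments (see \cite[Chapter 7]{montgomery}), and controls suprema by a Sobolev inequality, as in Gallagher's lemma and in \cite{cd}.
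\end{remark}

\section{Certain words and their lengths}

\subsection{Plan of proof and comparison with the spectral method}
The bound \eqref{good} comes from the frequencies near $T=X^{1/3}$. We keep the spectral method for the lower frequencies, and treat the critical ones as exponential sums over words in $\Gamma$.

An estimate for most groups at a fixed centre does not suffice, since there are about $T^3$ essentially different choices of centre and radius. We therefore first apply the Cauchy--Schwarz inequality, in such a way that the resulting sum of squares hardly depends on the centre. Its moments over $\mathcal T$ are bounded by counting near coincidences among gradients of lengths. That count is controlled by the sums of section \ref{sums}, which exhibit square-root cancellation unless the words are degenerate. Degenerate elements are removed in section \ref{degenerate}.

\subsection{Coordinates and test functions}
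Both theorems are local on $\mathcal T$. Fix a point of $\mathcal T$, represented by a group $\Gamma$ acting on the unit disc $\mathbb D$. Solving the Beltrami equation for harmonic differentials gives coordinates $\tau\in\R^m$ about this point and diffeomorphisms $\Phi_\tau$ of $\mathbb D$, smooth in all variables, such that $\gamma_\tau=\Phi_\tau\gamma\Phi_\tau^{-1}$ is an isometry depending real-analytically on $\tau$; see \cite{it}. As $\Gamma$ is finitely generated, all the maps $\tau\mapsto\gamma_\tau\in\mathrm{PSL}_2(\mathbb C)$ extend holomorphically to one complex ball. We usually drop the subscript $\tau$. Let $U$ be a small real neighbourhood of $0$, and $\cF\subset\mathbb D$ a closed disc about $0$ containing a fundamental domain for each $\tau\in U$. Put
\[
L(\gamma)=-\log|\gamma'(0)|.
\]
For real $\tau$ this equals $2\log\cosh(\rho(0,\gamma0)/2)=\rho(0,\gamma0)+O(1)$.

If $P_1,P_2$ are the endpoints of $\ell$, then
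\[
\cosh\rho(\gamma z,\ell)=\frac{2|\gamma z-P_1||\gamma z-P_2|}{|P_1-P_2|\,|\gamma'(z)|\,(1-|z|^2)}.
\]
Given $\tau_0\in U$, choose \emph{representatives} $\gamma$ of $\langle g\rangle\backslash\Gamma$ such that, at $\tau_0$, the projections of $0$ and $\gamma0$ to $\ell$ are at most $\mu$ apart. Then $|\gamma0-P_j|\ge2c_\cH$ for some $c_\cH>0$. Let $\psi(\tau,\zeta)$ be a smooth function which equals $\log(2|\zeta-P_1||\zeta-P_2|/|P_1-P_2|)$ when both $|\zeta-P_j|\ge c_\cH$. For all $\gamma\in\Gamma$ define
\begin{equation}\label{f}
f_\gamma(\tau,z)=\psi(\tau,\gamma z)-\log|\gamma'(z)|.
\end{equation}
Thus $f_\gamma=L(\gamma)+O_\cH(1)$ on $\cF$. For $z\in\cF$ and large $r$,
\begin{equation}\label{count}
N\bigl(\cH,e^r/(1-|z|^2);z\bigr)=\#\{\text{representatives }\gamma:f_\gamma(\tau,z)\le r\}.
\end{equation}
This holds at $\tau_0$, and also for $\tau$ close to $\tau_0$, because $\gamma_\tau0$ is Lipschitz in $\tau$ uniformly in $\gamma$ (see subsection \ref{words}).

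From now on $R$ is a large integer, $X=e^R$ and $T=X^{1/3}$.

\begin{lemma}\label{smoothing}
Let $0<\delta<1/100$. There is a function $h\ll_\delta1$, supported in $|r|\le2X^{2\delta}/T$, such that $\hat h(t)\ll_\delta1/|t|$, the integral of $|\hat h|$ over $|t|\notin[TX^{-3\delta},TX^{3\delta}]$ is $O_\delta(X^{-2})$, and the following holds. If
\[
S(\tau,z,r)=\sum_{\text{representatives }\gamma}h(r-f_\gamma(\tau,z)),
\]
then for $X\le x\le eX$ and $z\in\cF$ the group $\Gamma_\tau$ satisfies
\[
E(\cH,x;z)\ll_{\tau,\cH,\delta}X^{2/3-\delta}+\sup_{|r-R|\le C}|S(\tau,z,r)|,
\]
where $C$ depends only on $\cF$.
\end{lemma}

\begin{proof}
We use the following estimate, uniform in $z$, for large $x_0$ and $1\le Y\le x_0/2$:
\begin{equation}\label{spectral}
\frac1Y\int_{x_0}^{x_0+Y}E(\cH,\sqrt{1+x^2};z)\,dx\ll x_0Y^{-1/2}+x_0^{1/2}\log x_0.
\end{equation}
It is contained in \cite[sections 2.3 and 3]{cp}. Indeed, the corresponding mean of $N$ is the function $A(f^+)(z)$ of that paper. The eigenvalues $\ge1/4$ contribute at most the right side of \eqref{spectral}, and $z$ enters only through the local Weyl law. Each small eigenvalue contributes the mean of $A(s_j)\hat u_ju_j(z)x^{s_j}$, up to $O(x_0^{1/2})$.

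Let $\chi\ge0$ and $\varphi$ be even smooth functions supported in $[-1,1]$, with integral $1$, such that the moments of $\varphi$ of orders $1,\dots,\lceil3/\delta\rceil$ vanish. Put $T_+=TX^\delta$, $T_-=TX^{-2\delta}$, $\chi_+(r)=T_+\chi(T_+r)$, $\varphi_-(r)=T_-\varphi(T_-r)$ and
\[
h=1_{[0,\infty)}*(\chi_+-\chi_+*\varphi_-),\qquad \hat h(t)=\hat\chi(t/T_+)\,\frac{1-\hat\varphi(t/T_-)}{it}.
\]
The stated properties of $h$ follow. The function $\mathcal N(r)$ in \eqref{count} is increasing, so it lies between the two values $\mathcal N*\chi_+(r\pm1/T_+)$. Also $\mathcal N*\chi_+=S+\mathcal N*\chi_+*\varphi_-$. The kernel $\chi_+*\varphi_-$ is even, has integral $1$, has support of length $O(1/T_-)$, and has derivative $O(T_-^2)$. The shift and the convolution therefore change the main term by $O(X/T_++X/T_-^2)$. By \eqref{spectral} and partial integration, the convolution of the error term is $O((XT_-)^{1/2})=O(X^{2/3-\delta})$.
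\end{proof}

\subsection{Estimates for words}\label{words}
Let $B$ be a large integer. From here on, $C$ and the implied constants are independent of $B$ and $\cH$ unless we say otherwise, and $R$ is large in terms of both. We write
\[
F\lesssim G\quad\text{for}\quad|F|\le X^{C/B}G,
\]
and $F\approx G$ if $F\lesssim G\lesssim F$. In particular, powers of $R$ and constants depending on $B$ and $\cH$ are $\lesssim1$.

The following definitions are made at $\tau=0$. Suppose that every point is within $C_0$ of $\Gamma0$, and let $c_0>0$ be small. A \emph{letter} is an $a\in\Gamma$ with $|\rho(0,a0)-B|\le2C_0+1$. A \emph{word} is a sequence $x=a_1\cdots a_n$ of letters with $|a_j^{-1}0-a_{j+1}0|\ge c_0$ for all $j$. We also write $x$ for the product in $\Gamma$, and $x[j,l]=a_{j+1}\cdots a_l$. The inverse of a word is a word.

Every $\gamma$ with $\rho(0,\gamma0)\ge2B^2$ is represented by a word. To see this, divide the segment $[0,\gamma0]$ into equal parts of length between $B$ and $B+1$, and move the division points to $\Gamma0$. The angles at the new points are bounded below independently of $B$, so $c_0$ can be chosen independently of $B$.

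For a word $x$ with last letter $a$, put
\[
\Omega_x=\{\zeta\in\mathbb C:|\zeta|<2,\ |\zeta-a^{-1}0|>c_0/2\}.
\]
We may assume that $\cF\subset\Omega_x$. On $\Omega_a$ we have $|a'|\asymp e^{-B}$, the function $\log|a'|$ has Lipschitz constant $O(1)$, and $a\zeta=a0+O(e^{-B})$. Hence $b\,\Omega_b\subset\Omega_a$ whenever $ab$ is a word, and $b\,\Omega_b$ is at distance $\gg1$ from the boundary of $\Omega_a$. There are finitely many letters, so these facts persist for complex $|\tau|\le2r_B$, for some $r_B>0$. In particular $x_\tau\zeta$ is a bounded holomorphic function of $\tau$. We shrink $U$ so that $|\tau|\le r_B$ on $U$, and put
\[
\nabla=r_B\operatorname{grad}_\tau,\qquad\partial_\lambda=\lambda\cdot\nabla,\qquad\bL=(L,\nabla L).
\]
With this normalization, Cauchy's estimate for $\nabla$ has a constant independent of $B$, both for holomorphic functions and for their real parts.

\begin{lemma}\label{distortion}
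Let $x$ be a word with $l$ letters.

a) For complex $|\tau|\le2r_B$ and $\zeta,\tilde\zeta\in\Omega_x$ we have $L(x)=l(B+O(1))$ and
\[
\log|x'(\zeta)/x'(\tilde\zeta)|\ll|\zeta-\tilde\zeta|,\qquad|x\zeta-x\tilde\zeta|\asymp e^{-L(x)}|\zeta-\tilde\zeta|.
\]

b) If $\tau\in U$ and $pxy$ is a word, then $\nabla L(x)\ll l$, $\bL(xy)=\bL(x)+\bL(y)+O(1)$, and
\[
\bL(pxy)-\bL(px)-\bL(xy)+\bL(x)\ll(Ce^{-B})^l.
\]

c) There are at most $(Ce^B)^l$ words with $l$ letters. If $\tau\in U$ and $K\ge1$, at most $K^2C^l$ of them have $x0$ in a given Euclidean disc of radius $Ke^{-lB}$. The same holds for $x^{-1}0$.
\end{lemma}

\begin{proof}
Part a) follows from the chain rule and the identity
\begin{equation}\label{mobius}
(x\zeta-x\tilde\zeta)^2=x'(\zeta)x'(\tilde\zeta)(\zeta-\tilde\zeta)^2.
\end{equation}
For b), consider $L(x)-lB$, $L(xy)-L(x)-L(y)=\log|x'(0)/x'(y0)|$, and
\[
L(pxy)-L(px)-L(xy)+L(x)=\log|p'(x0)/p'(xy0)|.
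\]
These are real parts of holomorphic functions of $\tau$. They obey the stated bounds on the complex ball by a), and Cauchy's estimate gives the bounds for their gradients.

For c), discreteness shows that there are $O(e^B)$ letters and that a point lies in $O(1)$ of the sets $a\,\Omega_a$. By induction it lies in at most $C^l$ of the sets $x\,\Omega_x$. These have diameter at most $C^le^{-lB}$ and area at least $C^{-l}e^{-2lB}$, so we conclude by comparing areas.
\end{proof}

\begin{lemma}\label{types}
Fix $\tau\in U$. The words with $n$ letters can be partitioned into at most $C^n$ \emph{types} with the following properties. The indicator of a type $\cC$ is a product $\omega_1\cdots\omega_n$, where $\omega_j\in\{0,1\}$ depends only on the last $2\lceil\sqrt n\rceil$ letters of $x[0,j]$. If $x^*\in\cC$ and $\omega_1(x)=\dots=\omega_l(x)=1$, then
\[
\bL(x[j,l])=\bL(x^*[j,l])+O(1)\qquad(j\le l).
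\]
\end{lemma}

\begin{proof}
Let $d=\lceil\sqrt n\rceil$. For $kd<j\le(k+1)d$ put
\[
\mathbf e_j=\bL(x[(k-1)d,j])-\bL(x[(k-1)d,kd]),
\]
reading negative indices as $0$. The type of $x$ records the integer parts of the coordinates of all the $\mathbf e_j$ and of all the $n\mathbf e_{kd}$. By Lemma \ref{distortion}b), each $\lfloor\mathbf e_j\rfloor$ has $O(1)$ possible values once its predecessors are known. So there are at most $C^nn^{(m+1)\sqrt n}$ types, which is of the required form. By the same lemma,
\[
\bL(x[0,j])=\mathbf e_d+\mathbf e_{2d}+\dots+\mathbf e_{kd}+\mathbf e_j+O(1).
\]
Thus the data up to $j$ determine $\bL(x[0,j])$ up to $O(1)$. Finally, $\bL(x[j,l])=\bL(x[0,l])-\bL(x[0,j])+O(1)$.
\end{proof}

\section{Exponential sums}\label{sums}

Fix $\tau\in U$ and $z\in\cF$, and put $D=e^{B^2}$. We study sums with phase $(t+\partial_\lambda)f_x$. The parts of $x$ on the two sides of a subword $v$ interact with strength about $|t-\partial_\lambda L(v)|e^{-L(v)}$. We must exclude words for which the first factor is often small.

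\begin{definition}
A word $y$ is \emph{flat} if $|L(y)-0.17R|\le B$ and there are a unit vector $\bu\in\R^m$ and real numbers $c$ and $d\ge R/(2B)$ such that, for at least $R/B^3$ values of $j$, some $l$ satisfies
\[
|L(y[j,l])-d|\le B^3,\qquad|\bu\cdot\nabla L(y[j,l])-c|\le D^2.
\]
An element of $\Gamma$ is \emph{degenerate} if it is represented by a word with a flat subword.
\end{definition}

\begin{proposition}\label{expsum}
Let $x^*$ be a word with $n$ letters and $|L(x^*)-R|\le\log R$, and let $\cC$ be its type. Let $0\le n_1\le n_2\le n$, $t\in\R$ and $\lambda\in\R^m$, with
\[
X^{1/B}\le\Lambda_0:=|t|+|\lambda|\lesssim e^{B(n_2-n_1)}.
\]
Suppose either that $\lambda=0$, or that $|\lambda|\le X^{1/6}$ and $x^*$ has no flat subword. Let $\omega(x)$ be a product of functions bounded by $1$, each depending on at most $0.9B^{-1}\log\Lambda_0$ consecutive letters. Then, for any fixed choice of $x[n_2,n]$,
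\begin{equation}\label{square}
\sum_{x[n_1,n_2]}\Bigl|\sum_{x[0,n_1]}1_\cC(x)\,\omega(x)\exp\bigl(i(t+\partial_\lambda)f_x(\tau,z)\bigr)\Bigr|^2\lesssim e^{Bn_2}.
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{types} we may absorb $1_\cC$ into $\omega$. Note that $n\ll R/B$, so that $C^n\lesssim1$.

\emph{Step 1: a moving window.} Put
\[
\kappa(j,l)=\bigl(|t-\partial_\lambda L(x^*[j,l])|+|\lambda|\bigr)e^{-L(x^*[j,l])}.
\]
Up to constants, the first factor lies between $\Lambda_0/R$ and $\Lambda_0R$. Adding a letter at either end multiplies $\kappa$ by $e^{-B+O(1)}$.

Let $C_1$ be a large constant, and $k_0$ the largest integer with $k_0B\le n_1-C_1R/B^2$. If $k_0<0$, then \eqref{square} is trivial. For $0\le k\le k_0$ let $j_k$ be the least $j$ with $\kappa(kB,j)\le1$. It satisfies $L(x^*[kB,j_k])=\log\Lambda_0+O(\log R)$. In particular $j_k$ exists and $j_k\le n_2-R/B^2$, if $C_1$ is large enough. Moreover,
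\begin{equation}\label{window}
\kappa((k+1)B,j_k)=De^{O(B)},\qquad j_{k+1}-j_k=B+O(1),
\end{equation}
and $v_k^*=x^*[(k+1)B,j_k]$ has at least $0.9B^{-1}\log\Lambda_0$ letters.

Call $k$ \emph{good} if $|t-\partial_\lambda L(v_k^*)|\ge D^2|\lambda|$, and \emph{bad} otherwise. If $k$ is bad, then $|\lambda|\ge X^{1/(2B)}$, and \eqref{window} gives $L(v_k^*)=\log|\lambda|+O(B^2)\le R/6+B^3$. There are at most $400$ subwords $y$ of $x^*$ with $|L(y)-0.17R|\le B$ such that each of these $v_k^*$ lies in one of them. None of them is flat. Taking $\bu=\lambda/|\lambda|$, $c=t/|\lambda|$ and $d=\log|\lambda|$, we see that at most $400R/B^3$ values of $k$ are bad.

\emph{Step 2: a recursion.} For an initial part $p$ of $x$, let $\omega(p)$ be the product of those factors of $\omega$ that involve only letters of $p$. Write $x=ouy$ with $u=x[kB,j_k]$, and define
\[
F_k(u;y)=\sum_o\omega(ou)\exp\Bigl(i(t+\partial_\lambda)\bigl(f_{ouy}(\tau,z)+\log|(uy)'(z)|\bigr)\Bigr).
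\]
We regard $F_k(u)$ as a function of the continuation $y$. For such functions put
\[
\|G\|=\sup_y|G(y)|+\sup_{y\ne\tilde y}\theta^{-l(y,\tilde y)}|G(y)-G(\tilde y)|,\qquad\theta=e^{-3B/4},
\]
where $l(y,\tilde y)$ is the number of common initial letters. This norm is submultiplicative, and $\|e^{iG}\|\le1+\|G\|$ for real $G$. The phase in $F_0(u)$ is $(t+\partial_\lambda)\psi(\tau,uyz)$. Since $e^{Bj_0}\approx\Lambda_0$, Lemma \ref{distortion}a) and Cauchy's estimate give $\|F_0(u)\|\lesssim1$.

Write two consecutive windows as $av$ and $vb$, where $a$ now denotes a word with $B$ letters and $b$ a word with $B+O(1)$ letters. A factor of $\omega$ that ends in $b$ does not involve $a$. Therefore
\begin{equation}\label{recursion}
F_{k+1}(vb;y)=\tilde\omega(vb)\sum_ae^{i\phi_a(by)}F_k(av;by),\qquad
\phi_a(y)=-(t+\partial_\lambda)\log|a'(vyz)|,
\end{equation}
with $|\tilde\omega|\le1$. We claim that, for each $v$,
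\begin{equation}\label{step}
\sum_b\|F_{k+1}(vb)\|^2\le\sum_a\|F_k(av)\|^2\cdot
\begin{cases}De^{O(B)}&\text{if $k$ is good},\\ D^7&\text{if $k$ is bad}.\end{cases}
\end{equation}
By Lemma \ref{types} we may assume that $\bL(v)=\bL(v_k^*)+O(1)$, as otherwise both sides vanish.

\emph{Step 3: the phase is almost bilinear.} Put $\xi_a=-a''(v0)/(2a'(v0))$ and $\eta(y)=(vyz-v0)/v'(0)$. Since $a$ is a M\"obius map,
\[
a'(vyz)=a'(v0)\bigl(1+v'(0)\xi_a\eta(y)\bigr)^{-2}.
\]
By Lemma \ref{distortion}a), $\xi_a$ and $\|\eta\|$ are $O(1)$ on the complex ball. So $\|\partial_\lambda(\xi_a\eta)\|\ll|\lambda|$. When the logarithm is expanded, the terms of order two and higher contribute $o(1)$ to $\|\phi_a\|$, because $|v'(0)|^2\le\Lambda_0^{-3/2}$ on the complex ball.

For real $\tau$ put $s=v^{-1}0$. Then $v'(0)=-e^{-L(v)}|s|^{-2}\bar s\cdot v0$. Both $v0$ and $\bar s=v''(0)/(2v'(0))$ have modulus near $1$ and extend to bounded holomorphic functions of $\tau$. Hence $\partial_\lambda\log v'(0)=-\partial_\lambda L(v)+O(|\lambda|)$. With $\Pi(\zeta)=\zeta/(1-\zeta)$, direct computation gives
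\[
v'(0)\xi_a\eta(y)=e^{-L(v)}|s|^{-2}\,\Pi\bigl(v0\cdot\overline{a^{-1}0}\bigr)\,\Pi(\bar s\cdot yz).
\]
The two values of $\Pi$ are $-v0\cdot\xi_a$ and $\bar s\,\eta(y)$, so they are bounded. Let $\alpha_a$ and $\beta(y)$ be their imaginary parts. Since
\[
\Re\,\Pi(\zeta)=-\frac12+\frac{1-|\zeta|^2}{2|1-\zeta|^2},
\]
the first has real part $-\frac12+O(D^{-1}e^{O(B)})$. The real part of the second is $-\frac12+o(1)$ as $R\to\infty$, because $v$ and $y$ are long. This also holds in the norm $\|\cdot\|$, since $\eta(y)-\eta(\tilde y)\ll(Ce^{-B})^{l(y,\tilde y)}$ and $Ce^{-B}<\theta$. We conclude that
\begin{equation}\label{bilinear}
\phi_a(y)=c_a-\Theta\alpha_a\beta(y)+r_a(y),\qquad\Theta=2|s|^{-2}(t-\partial_\lambda L(v))e^{-L(v)},
\end{equation}
where $c_a$ is a real constant and $\|r_a\|\ll1+|\lambda|e^{-L(v)}$.

By \eqref{window}, $\|e^{i\phi_a}\|\le D^2$ in all cases. There are at most $De^{O(B)}$ choices for each of $a$ and $b$, so \eqref{step} follows for bad $k$.

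\emph{Step 4: good $k$.} Now $|\Theta|=De^{O(B)}$ and $\|r_a\|\ll1$. Thus $G_a=e^{i(c_a+r_a)}F_k(av)$ satisfies $\|G_a\|\ll\|F_k(av)\|$. Choose a continuation $y_b$ for each $b$, and any real numbers $\beta_b=\beta(by_b)+O(D^{-1}e^{O(B)})$.

The real parts in Step 3 are nearly constant. So if $\alpha_a$ lies in a given interval of length $1/|\Theta|$, then $a^{-1}0$ lies in a disc of radius $D^{-1}e^{O(B)}$. By Lemma \ref{distortion}c) this leaves $e^{O(B)}$ choices of $a$. The same applies to $\beta_b$ and $b0$. The double large sieve \cite[Lemma 2.4]{bi} states that if $|\Theta|\ge1$, and each of two sets of reals of size $O(1)$ has at most $K$ points in any interval of length $1/|\Theta|$, then the matrix $(e^{-i\Theta\alpha\beta})$ has operator norm $O(K|\Theta|^{1/2})$. Our matrix therefore has norm at most $D^{1/2}e^{O(B)}$.

Fixing an extension of each initial segment and telescoping, write $G_a=\sum_{l\ge0}G_{a,l}$, where $G_{a,l}$ depends on the first $l$ letters and $|G_{a,l}|\le\theta^{l-1}\|G_a\|$. For fixed $l$, sort the $b$ into at most $(Ce^B)^l$ groups according to the first $l$ letters of $by_b$, and use the matrix bound in each group. Since $\sum_l(Ce^B)^{l/2}\theta^{l-1}\le e^{O(B)}$, Minkowski's inequality gives
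\begin{equation}\label{sieve}
\sum_b\Bigl|\sum_a\alpha_a^\iota\,e^{-i\Theta\alpha_a\beta_b}G_a(by_b)\Bigr|^2\le De^{O(B)}\sum_a\|G_a\|^2\qquad(\iota=0,1).
\end{equation}

The case $\iota=0$ bounds the supremum part of the norms in \eqref{step}. For the other part, choose for each $b$ two continuations $y_b,\tilde y_b$ with $l_b$ common initial letters, and subtract the two values of \eqref{recursion}. The change in the exponential gives $\Theta(\beta(by_b)-\beta(b\tilde y_b))$, which is at most $e^{O(B)}\theta^{l_b}$ in modulus, times an average of sums as in \eqref{sieve} with $\iota=1$. The change in $G_a$ gives at most $\theta^{B+O(1)+l_b}\sum_a\|G_a\|$. After division by $\theta^{l_b}$, the squares of these last terms add up to at most $D^{1/2}e^{O(B)}\sum_a\|G_a\|^2$. This proves \eqref{step}.

\emph{Step 5: conclusion.} Iterate \eqref{step} up to $k=k_0$. We have $k_0B\le n\ll R/B$ and $j_k=j_0+kB+O(k)$, and the bad steps cost at most $D^{2800R/B^3}\lesssim1$. Thus $\sum_u\|F_k(u)\|^2\lesssim e^{Bj_k}$. For fixed $x[kB,n]=uy$, the sum over $x[0,kB]$ in \eqref{square} has modulus at most $\|F_k(u)\|$. There are $\lesssim1$ choices for $x[kB,n_1]$ and $\lesssim e^{B(n_2-j_k)}$ choices for $x[j_k,n_2]$. So \eqref{square} follows from the Cauchy--Schwarz inequality.
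\end{proof}

Take $\lambda=0$, $n_2=n$ and $e^{B(n-n_1)}\approx|t|$. One more application of Cauchy--Schwarz gives, for $\cC$ and $\omega$ as above and with no assumption on flat subwords,
\begin{equation}\label{single}
\sum_{x\in\cC}\omega(x)e^{itf_x(\tau,z)}\lesssim(X|t|)^{1/2}\qquad(X^{1/B}\le|t|\le X^{1/2}).
\end{equation}

\section{The degenerate case}\label{degenerate}

The next lemma is where we use that $\tau$ really deforms the group.

\begin{lemma}\label{rare}
After shrinking $U$, there is a $c_1\in(0,0.03]$, depending on $B$, such that for $\tau\in U$ and large $R$ the flat words represent at most $X^{0.17-c_1}$ elements of $\Gamma$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $B$. Let $\mathfrak g_\tau$ be the pullback of the hyperbolic metric by $\Phi_\tau$, and put $V(v)=\frac12(\nabla\mathfrak g_\tau)(v,v)$ for unit vectors $v$. Through $\Phi_\tau$, this is a smooth $\Gamma_\tau$-invariant function on the unit tangent bundle, with values in $\R^m$. By the first variation formula, $\nabla L(\gamma)$ is the integral of $V$ along $[0,\gamma0]$, up to $O(1)$. Moving the endpoints of a segment by $O(1)$ changes the integral by $O(1)$, since the two segments converge exponentially.

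Pass to a closed surface covering $\Gamma\backslash\mathbb D$. Its area does not depend on $\tau$, so $V$ has mean zero for the Liouville probability measure $\mathbb P$. By Ratner's theorem \cite{ratner}, $r^{-1/2}\int_0^rV$ converges in law to a centred Gaussian vector, the integral being taken along the geodesic flow. If its variance vanished in a direction $\bu\ne0$, then $\bu\cdot V$ would be a coboundary, with integral zero over every closed geodesic \cite{ratner,livsic}. Every length function would then be stationary in the direction $\bu$. This is impossible, since their differentials span the cotangent space of Teichm\"uller space \cite{wolpert}. So the Gaussian is nondegenerate. Hence, for any $A',\epsilon'>0$, there is an integer $r_0$ with
\begin{equation}\label{clt}
\mathbb P\Bigl(\Bigl|\bu\cdot\int_0^{r_0}V-c\Bigr|\le A'\Bigr)\le\epsilon'\qquad(|\bu|=1,\ c\in\R).
\end{equation}
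Applying this at $\tau=0$ with $A'+1$ and $\epsilon'/2$, we obtain it for all $\tau$ near $0$ by continuity.

Let $y$ be flat. By Lemma \ref{distortion}b), each point $y[0,j]0$ is within $O(1)$ of the point at time $L(y[0,j])$ on $[0,y0]$. So for every direction at $0$ within $X^{-0.17}$ of that of $y0$, we have
\begin{equation}\label{confined}
\Bigl|\bu\cdot\int_s^{s+d}V-c\Bigr|\le A
\end{equation}
for at least $R/B^3$ integers $s\in[0,R]$, where $A$ depends on $B$. We may take $c$ and $d$ to be integers of size $O(R)$, with $d\gg R$, and take $\bu$ in a $1/R$-net. This leaves $R^{O(1)}$ choices. The arcs of directions belonging to distinct elements of $\Gamma$ have bounded overlap. It therefore suffices to show that, for fixed $\bu,c,d$, these directions have exponentially small measure.

Let $\mathcal P_s$ be nested dyadic partitions of the circle of directions into arcs of length $\asymp e^{-s}$. On an arc of $\mathcal P_s$, the integral of $V$ over any subinterval of $[0,s]$ varies by $O(1)$. Let $E_s$ be the union of the arcs of $\mathcal P_{s+d}$ on which \eqref{confined} holds somewhere. If $I\in\mathcal P_{s+d-r_0}$, then on $I\cap E_s$ the integral of $\bu\cdot V$ over $[s+d-r_0,s+d]$ lies in one interval of length $2A+O(1)$. At time $s+d-r_0$, the arc $I$ has become an arc of length $\asymp1$ on a large circle. Thicken it by unit discs in the weak stable leaves. This changes $\int_0^{r_0}V$ by $O(1)$, and makes arc length comparable to Liouville measure, uniformly in $r_0$. By \eqref{clt} we can thus fix $r_0$ so that
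\[
|I\cap E_s|\le4^{-B^3}|I|.
\]
Consequently an intersection of $K$ sets $E_s$, with distinct $s$ in one class modulo $r_0$, has relative measure at most $4^{-KB^3}$. Each of our directions lies in such an intersection with $K\ge R/(r_0B^3)$. There are at most $r_02^{R/r_0+1}$ sets of indices, so the relative measure of these directions is at most $2r_02^{-R/r_0}$.
\end{proof}

\begin{lemma}\label{shell}
After shrinking $U$ again, the following holds for large $R$. Let $\tau_0,\tau\in U$ with $|\tau-\tau_0|\le X^{-1/6}$, and let $z\in\cF$ and $|r-R|\le C$. Then at most $X^{2/3-c_1/4}$ elements $\gamma$ that are degenerate at $\tau_0$ satisfy
\[
|f_\gamma(\tau,z)-r|\le1/T_1,\qquad T_1=X^{1/3-2c_1/3}.
\]
\end{lemma}

\begin{proof}
We use a second system of words, with $B$ replaced by an integer $B_1$ that is large in terms of $c_1$. In this proof $\lesssim$ refers to $B_1$, and types are taken at $\tau$.

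Write $\gamma=x_1yx_2$ with $y$ flat, and represent $\gamma$ by a word $x$ of the new system, with $n$ letters. The points $x_10$ and $x_1y0$, and all the points $x[0,j]0$, lie within $O(1)$ of $[0,\gamma0]$. So some $x[j,l]$ lies in $\mathcal Ky\mathcal K$, where $\mathcal K\subset\Gamma$ is finite and independent of $R$. Here $e^{B_1(l-j)}\approx X^{0.17}$. By Lemma \ref{rare}, the union $\mathcal B$ of the sets $\mathcal Ky\mathcal K$ has $\lesssim X^{0.17-c_1}$ elements.

Fix $n,j,l$, for which there are $O(R^3)$ choices. Let $\mathcal W$ be the set of words $x$ with $x[j,l]\in\mathcal B$ whose type contains a word with $|L-R|\le\log R$. Lemma \ref{distortion}c) gives $\#\mathcal W\lesssim X^{1-c_1}$. By the positivity of the Fej\'er kernel, the number to be estimated is
\[
\ll\frac1{T_1}\int_0^{T_1}\Bigl|\sum_{x\in\mathcal W}e^{itf_x(\tau,z)}\Bigr|\,dt.
\]
The range $t\le X^{1/B_1}$ contributes $\lesssim X^{1-c_1}$ to the integral. For $X^{1/B_1}\le t\le X^{1/5}$, fix the letters of $x[j,l]$ and apply \eqref{single}. This range contributes $\lesssim X^{0.17+0.5+0.3}\le X^{1-c_1}$. For $t\ge X^{1/5}$, the indicator of $x[j,l]\in\mathcal B$ is itself an allowed weight in \eqref{single}, because $0.17<0.9/5$. This range contributes $\lesssim X^{1/2}T_1^{3/2}$. The number is therefore
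\[
\lesssim X^{1-c_1}/T_1+(XT_1)^{1/2}=2X^{2/3-c_1/3},
\]
which suffices when $B_1$ is large.
\end{proof}

\section{Averaging results}\label{averaging}

Put $\delta=\min\{c_1/5,1/(3B)\}$, and let $S$ be as in Lemma \ref{smoothing}. Let $U'$ be a neighbourhood of $0$ with compact closure in $U$. Neither $\delta$ nor $U'$ depends on $\cH$.

\begin{proposition}\label{moment}
Fix an even $k\ge2$ and $0<\nu\le1/4$, on which the constants may now depend, and put
\[
\sigma=\min\{(k-1)\nu,\ (m+1-3k)/2-3\nu\}.
\]
The set of $\tau\in U'$ such that $|S(\tau,z,r)|>2X^{2/3-\delta}$ for some $z\in\cF$ and $|r-R|\le C$ can be covered by $\lesssim T^{m-\sigma}$ cubes of side $1/T$.
\end{proposition}

\begin{proof}
Put
\[
W=T^{1/2}X^{1/B},\qquad J=T^\nu,\qquad\Lambda=T/J^2\ge T^{1/2}.
\]
Cover $U'$ by $O(W^m)$ cubes of side $1/W$. Fix one of them, $\mathcal Q$, with centre $\tau_0$, and divide it into cubes $I$ of side $\asymp1/T$. We show that $\lesssim(T/W)^mT^{-\sigma}$ of the $I$ meet the set in question. Representatives, types and degeneracy are taken at $\tau_0$.

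\emph{Step 1: Cauchy--Schwarz.} Choose one word for each nondegenerate representative with $|L-R|\le\log R$, and let $\cG$ be the set of these words. By Lemma \ref{shell}, $S$ differs from $S_\cG=\sum_{x\in\cG}h(r-f_x)$ by at most $X^{2/3-\delta}$ on $\mathcal Q$.

Split $\cG$ according to the number $n$ of letters and the type $\cC$. There are $\lesssim1$ parts. In each part choose $n_1\le n_2$ with $e^{B(n-n_2)}\approx J$ and $e^{B(n_2-n_1)}\approx\Lambda$, and write $x=pyq$ with $y=x[n_1,n_2]$. The numbers of choices for $p$, $y$ and $q$ are $\lesssim XJ/T$, $\lesssim\Lambda$ and $\lesssim J$, respectively. By \eqref{f},
\[
f_{pyq}(\tau,z)=f_{py}(\tau,qz)-\log|q'(z)|.
\]
Let $\chi\ge0$ be smooth, supported in $[1/2,3]$ and equal to $1$ on $[1,2]$. Let $T'$ run over the numbers $2^jTX^{-1/B}\le TX^{1/B}$, $j\ge0$. Fourier inversion and the Cauchy--Schwarz inequality give, for every $r$,
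\[
|S_\cG(\tau,z,r)|^2\lesssim1+\frac TJ\sum_{T',\,\cC,\,q}\cV(\tau,qz),
\]
where
\[
\cV(\tau,\zeta)=\int\chi(t)\sum_y\Bigl|\sum_{p:\,pyq\in\cG\cap\cC}\exp\bigl(itT'f_{py}(\tau,\zeta)\bigr)\Bigr|^2dt.
\]
The sum has $\lesssim J$ terms. Fix one of them. For $\tau\in\mathcal Q$ and $z\in\cF$, the point $qz$ lies in a set
\[
\mathcal Z=\{\exp(\varrho+i\vartheta):|\varrho|,|\vartheta-\vartheta_0|\le X^{C/B}/J\}.
\]
Since $X^{4/3-2\delta}\approx TX$, the inequalities of Minkowski and Chebyshev reduce the proposition to
\begin{equation}\label{goal}
\sum_I\sup_{\tau\in I,\ \zeta\in\mathcal Z}\cV(\tau,\zeta)^k\lesssim(T/W)^mX^kT^{-\sigma}.
\end{equation}

\emph{Step 2: dependence on the centre.} Expanding the square gives a sum over triples $(p,\tilde p,y)$ with phases $tT'\Delta$, where
\[
\Delta(\tau,\zeta)=(f_{py}-f_{\tilde py})(\tau,\zeta)=(f_p-f_{\tilde p})(\tau,y\zeta).
\]
For $\tau$ in the double of $\mathcal Q$ and $\zeta\in\mathcal Z$, the derivatives of $\Delta$ in $(\tau,\varrho,\vartheta)$ satisfy the following bounds, in which the exponent implicit in $\lesssim$ does not depend on the order.
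\begin{enumerate}
\item[(i)] Each derivative is $O_{B,\cH}(R)$.
\item[(ii)] Each derivative involving $\varrho$ or $\vartheta$ is $\lesssim1/\Lambda$.
\item[(iii)] Each derivative involving $\varrho$ exactly once is $\lesssim1/(J\Lambda)$.
\end{enumerate}
The first two follow from Lemma \ref{distortion}a), Cauchy's estimates and the chain rule, since $|y'|\lesssim1/\Lambda$ on the complex ball. For (iii), note that $pyq$ is a representative, so $\psi$ is given by its explicit formula near $py\zeta$. By \eqref{mobius},
\[
f_{py}(\tau,\zeta)=\log|\zeta-(py)^{-1}P_1|+\log|\zeta-(py)^{-1}P_2|+c(\tau).
\]
The points $(py)^{-1}P_j$ lie on the unit circle. Hence $\Delta$ is invariant under $\zeta\mapsto1/\bar\zeta$, that is, even in $\varrho$. So (iii) follows from (ii).

Divide $\mathcal Z$ into $\lesssim J$ boxes with sides $\asymp1/J$ in $\varrho$ and $\asymp1/J^2$ in $\vartheta$. On a unit cube, the supremum of $|F|$ is at most the sum of the $L^1$ norms of the derivatives of $F$ that have order at most one in each variable. After rescaling, the left side of \eqref{goal} is therefore
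\begin{equation}\label{sobolev}
\lesssim(T/W)^m\,J\,\max_\partial\,\sup_{\zeta\in\mathcal Z}\ W^m\int_{\mathcal Q}|\partial\cV(\tau,\zeta)|^k\,d\tau.
\end{equation}
Here $\partial$ runs over the products of distinct operators among $T^{-1}\partial_{\tau_j}$, $J^{-1}\partial_\varrho$ and $J^{-2}\partial_\vartheta$, including the empty product. By (i)--(iii), applying $\partial$ multiplies $e^{itT'\Delta}$ by a polynomial in $t$ whose coefficients are $\lesssim1$, together with all their $\tau$-derivatives.

\emph{Step 3: integration over the groups.} Fix $\partial$ and $\zeta$. Triples with $|\Delta|>T^{-1/2}$ throughout $\mathcal Q$ are negligible, by repeated partial integration in $t$. For the rest, apply H\"older's inequality in $t$, insert a smooth majorant of $1_{\mathcal Q}$, and expand the $k$-th power. We obtain a sum over $k$-tuples of triples, with phase $tT'\Psi$, where
\[
\Psi=\Delta_1-\Delta_2+\dots+\Delta_{k-1}-\Delta_k.
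\]
In the variable $W(\tau-\tau_0)$, the derivatives of this phase of order two and higher are $O_{B,\cH}(T'R/W^2)=o(1)$. If $|\operatorname{grad}_\tau\Psi(\tau_0)|\ge X^{3/B}T^{-1/2}$, its gradient is $\gg X^{1/B}$, and the tuple is negligible. Otherwise $\Psi$ varies by $\lesssim1/T$ on the double of $\mathcal Q$, and the integral over $t$ is negligible unless $\Psi(\tau_0)\lesssim1/T$.

Thus $W^m\int_{\mathcal Q}|\partial\cV|^k\lesssim1+\mathcal E$, where $\mathcal E$ counts the tuples that satisfy
\begin{equation}\label{conditions}
\Delta_1,\dots,\Delta_k\lesssim T^{-1/2},\qquad\Psi\lesssim1/\Lambda,\qquad\nabla\Psi\lesssim T^{-1/2}
\end{equation}
at $\tau_0$. By (ii), and since $\Lambda\ge T^{1/2}$, we may replace each $\Delta(\tau,\zeta)$ in \eqref{conditions} by
\[
\Delta(\tau,q_\tau0)=f_{pyq}(\tau,0)-f_{\tilde pyq}(\tau,0).
\]

\emph{Step 4: the majorant.} Choose $Q=T^{1/2}X^{-C/B}$ and $\Lambda_1=\Lambda X^{-C/B}$ so that \eqref{conditions} implies $|\Delta_j|\le1/Q$, $|\Psi|\le1/\Lambda_1$ and $|\nabla\Psi|\le1/Q$. With $K(s)=4s^{-2}\sin^2(s/2)$ we have
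\[
\mathcal E\ll\sum K(\Lambda_1\Psi)\prod_{l=1}^mK(Q\nabla_l\Psi)\prod_{j=1}^kK(Q\Delta_j).
\]
The terms are nonnegative, so we may extend the sum to all triples with $pyq,\tilde pyq\in\cC$. Now $K$ is the Fourier transform of the triangular probability density on $[-1,1]$. Let $t,s,\lambda_1,\dots,\lambda_m$ be independent random variables with triangular densities, on $[-\Lambda_1,\Lambda_1]$ for $t$ and on $[-Q,Q]$ for the others. Then
\[
\mathcal E\ll\mathbb E_{t,\lambda}\bigl(\mathbb E_s\,\Sigma(t+s,\lambda)\bigr)^k,
\]
where $\Sigma(t,\lambda)$ is the left side of \eqref{square} with $\omega=1$, $\tau=\tau_0$, $z=0$ and $x[n_2,n]=q$.

The type $\cC$ contains a word of $\cG$, and this word has no flat subword. Also $|\lambda|\le X^{1/6}$ and $|t+s|+|\lambda|\lesssim\Lambda$. Proposition \ref{expsum} therefore gives $\Sigma(t+s,\lambda)\lesssim X/J$, unless $|t+s|+|\lambda|\le X^{1/B}$. In that case we use the trivial bound $\Sigma\lesssim\Lambda(XJ/T)^2=X^2/T$. This case requires $|\lambda|\le X^{1/B}$ and $|t|\le2Q$, which has probability $\lesssim Q^{1-m}/\Lambda$. Given $t$ and $\lambda$, it has probability $\lesssim1/Q$. Hence
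\[
J\mathcal E\lesssim J\Bigl(\frac XJ\Bigr)^k+\frac{JQ^{1-m}}\Lambda\Bigl(\frac{X^2}{TQ}\Bigr)^k
\lesssim X^k\bigl(J^{1-k}+J^3T^{(3k-m-1)/2}\bigr)\ll X^kT^{-\sigma}.
\]
Together with \eqref{sobolev}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal X$ be the set of groups for which no $\delta>0$ has the stated property. Take $k=2$ and $\nu=1/8$ in Proposition \ref{moment}. Since $m\ge6$, we get $\sigma=1/8$.

By Lemma \ref{smoothing}, if $\tau\in\mathcal X\cap U'$, then for some $\cH$ it lies in the set of Proposition \ref{moment} for infinitely many integers $R$. Since $T=e^{R/3}$, the series $\sum_RT^{m-\sigma-d}X^{C/B}$ converges for $d>m-\sigma+3C/B$. There are countably many classes $\cH$, so
\[
\dim(\mathcal X\cap U')\le m-1/8+3C/B.
\]
Here $C$ does not depend on $B$. Thus, for each $\epsilon>0$, every point of $\mathcal T$ has a neighbourhood in which $\mathcal X$ has dimension at most $m-1/8+\epsilon$. Countably many of these neighbourhoods cover $\mathcal T$, and we let $\epsilon\to0$.
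\end{proof}

\begin{remark}
For large $m$ one can take $\nu=1/4$ and $k$ close to $2m/7$. This gives $\dim\mathcal X\le13m/14+O(1)$.
\end{remark}

\section{Application to the classical problem}\label{classical}

\begin{proof}[Proof of Theorem \ref{second}]
For $w\in\cF$, take $\psi=2\log|1-\bar w\zeta|$ near the closed unit disc in \eqref{f}, and regard every element of $\Gamma$ as a representative. Then
\[
2\cosh\rho(\gamma z,w)+2=\frac{4e^{f_\gamma}}{(1-|z|^2)(1-|w|^2)}.
\]
The analogue of \eqref{spectral} is
\[
\frac1Y\int_{x_0}^{x_0+Y}E(x;z,w)\,dx\ll x_0Y^{-1/2}+x_0^{1/2}\log x_0,
\]
uniformly in $z$ and $w$. This is the smoothed estimate behind Selberg's theorem; see the proof of \cite[Theorem 12.1]{iwaniec}. So Lemma \ref{smoothing} holds for $E(x;z,w)$. Sections \ref{sums} and \ref{degenerate} use only the smoothness of $\psi$, and hold uniformly in $w$.

In Proposition \ref{moment}, treat $w$ as two further coordinates, so that $\mathcal Q$ and the $I$ are cubes in $(\tau,w)$, of dimension $m+2$. In Step 3 we integrate by parts in all $m+2$ coordinates, and keep only the gradient in $\tau$ in \eqref{conditions}. Step 4 is then unchanged.

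Only (iii) needs a new argument. With $w_1=(py)^{-1}w$ we have $f_{py}=2\log|1-\bar w_1\zeta|+c(\tau,w)$. So at $\varrho=0$,
\[
\partial_\varrho f_{py}=1-\frac{1-|w_1|^2}{|1-\bar w_1\zeta|^2}.
\]
The denominator is bounded below, and the numerator is $|((py)^{-1})'(w)|(1-|w|^2)$. Hence the fraction and its derivatives in $(\tau,w,\vartheta)$ are $\lesssim J/X\le1/(J\Lambda)$. The constant $1$ cancels in $\Delta$, and (iii) again follows from (ii).

The exceptional pairs $(\tau,w)$, and so also their projections to $U'$, are therefore covered by $\lesssim T^{m+2-\sigma}$ cubes of side $1/T$. Take $k=10$ and $\nu=1/4$. Since $m\ge36$, we get $\sigma=9/4$. We conclude as in the proof of Theorem \ref{main}.
\end{proof}

\end{document}
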